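\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{informal}{Main Result}
\newtheorem{openq}{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\REV}{\mathsf{Rev}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\VAL}{\mathsf{Val}}
\newcommand{\CAP}{\mathsf{cap}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\out}{\overline{F}}

\title{Approximation Schemes for a Matroid-Constrained Buyer\\ with Independent Items via Capped Menus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

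\begin{abstract}
A seller offers $n$ items to one buyer, who draws her item values independently and is additive up to a matroid constraint. We prove that for every matroid and every fixed $\eps>0$, a menu earning a $1-\eps$ fraction of the optimal revenue can be found in polynomial time. The values may have any range. The menu has polynomial \emph{symmetric} menu complexity, although neither the matroid nor the distribution need have any symmetry. For general matroids, the previous guarantees were constant-factor approximations.

We also show that the use of symmetry cannot be avoided. For a partition matroid with i.i.d.\ values, every menu whose approximation ratio exceeds $16/17$ by a constant has $2^{\Omega(n)}$ options. So near-optimal revenue from a matroid buyer has menu complexity $2^{\Theta(n)}$, while its symmetric menu complexity and its computational complexity are polynomial.
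\end{abstract}

\section{Introduction}

Optimal mechanisms for several items are hard to compute, even for one buyer with independent values~\cite{DDT14,CDOPSY15}. Simple mechanisms recover a constant fraction of the optimum~\cite{CHK07,BILW14,RW15}. Between these two facts lies the question of how much computation, and how complicated a menu, a $1-\eps$ fraction requires.

Kothari, Mohan, Schvartzman, Singla and Weinberg~\cite{KMSSW19} gave quasi-polynomial bounds for a unit-demand buyer. They asked whether the bounds can be made polynomial, and whether subexponential bounds hold for additive or subadditive buyers. They also asked how many options an ordinary menu needs in these settings. We settle all three measures, up to the dependence on $\eps$, for the class of buyers who are additive up to a matroid constraint.

\subsection{Main Result Part 1: Polynomial Computational Complexity}

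The buyer has independent values $v_1,\dots,v_n$. Her value for a set $S$ is the largest total value of a subset of $S$ that is independent in a known matroid. Unit-demand and additive buyers are the two extreme cases. A buyer who can use one item from each of many categories is a typical case in between. The seller lists lotteries with prices, and the buyer takes her favorite.

\begin{informal}[Informal, see Theorem~\ref{thm:main}]
For every $\eps>0$ and every matroid, a $(1-\eps)$-approximation to the optimal revenue can be found in polynomial time.
\end{informal}

\subsection{Main Result Part 2: Polynomial Symmetric Menu Complexity}

Our menus consist of \emph{capped options}. A capped option has a price and a cap $\kappa_i$ for each item. After paying, the buyer designs her own lottery, subject to receiving each item $i$ with probability at most $\kappa_i$. This rule treats items with equal caps alike, whatever the matroid is. It is therefore cheap in the symmetric menu complexity of~\cite{KMSSW19}, which counts options up to permutations of the items.

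\begin{informal}[Informal, see Theorem~\ref{thm:main}]
Polynomially many capped options suffice for a $(1-\eps)$-approximation. In particular, polynomial symmetric menu complexity suffices.
\end{informal}

\subsection{Main Result 3: Exponential Menu Complexity}

A capped option stands for exponentially many lotteries, and the buyer really needs them.

\begin{informal}[Informal, see Theorem~\ref{thm:lower}]
For a partition matroid with i.i.d.\ three-point values and any $\eps<1/17$, every $(1-\eps)$-optimal menu has $2^{\Omega(n)}$ options.
\end{informal}

Selling separately also has exponentially many options, but for an additive buyer a polynomial menu approximates it~\cite{BGN17}. In our example no short menu comes close. The two measures are thus exponentially far apart for approximation, and here it is the symmetric one that agrees with computational complexity.

\subsection{Approximating Asymmetric Instances via Symmetries}

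The method of~\cite{KMSSW19} rounds the distribution until it is symmetric and then applies~\cite{DW12}. A general matroid has no automorphisms, so rounding the distribution cannot make the instance symmetric. We find the symmetry in a near-optimal mechanism instead. A regularity argument partitions the items into a constant number of classes, and the mechanism is averaged within each class. The partition depends on the unknown optimum, but a linear program can find a fractional substitute for it.

\subsection{Related Work}

Constant-factor approximations for matroid buyers follow from~\cite{RW15,CM16,CZ17}, and Cai, Oikonomou and Zhao~\cite{COZ22} compute such mechanisms efficiently in greater generality. The closest work is~\cite{KMSSW19}, which also gives schemes for $k$-demand buyers with i.i.d.\ items or with marginals of constant support. Jin and Lu~\cite{JL26} report its quasi-polynomial scheme as the best known for a unit-demand buyer. Other schemes assume symmetry~\cite{DW12} or monotone hazard rates~\cite{CH13}. Exact optimization is hard even for i.i.d.\ items~\cite{LLW26}. Menu complexity is due to Hart and Nisan~\cite{HN13}. Rubinstein and Zhao~\cite{RZ21} prove exponential communication lower bounds for richer classes such as XOS.

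We borrow several ideas. Splitting values into large and small ones is the core--tail decomposition~\cite{LY13,BILW14}. Discounting prices to absorb small incentive errors is the nudge attributed to Nisan (see~\cite{CHK07}). Our treatment of very high values follows~\cite{BGN17,KMSSW19}, and averaging over symmetries comes from~\cite{DW12}. Lemma~\ref{lem:regular} is an energy-increment argument in the style of~\cite{FK99}. Lemma~\ref{lem:generic} is a matroid analogue of stable regularity~\cite{MS14}.

\subsection{Discussion and Open Problems}

The exponent of our running time grows at least like a tower in $1/\eps$, so the algorithm is not practical. We treat one buyer only, and we do not treat general subadditive valuations.

\begin{openq}
Is there a scheme for all matroids with running time $f(\eps)\cdot\mathrm{poly}(n)$?
\end{openq}

\begin{openq}
Does polynomial symmetric menu complexity suffice for every gross substitutes buyer over independent items?
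\end{openq}

\subsection{Roadmap}

Section~\ref{sec:prelim} gives definitions and Section~\ref{sec:overview} the formal statements. Section~\ref{sec:setup} collects tools. Section~\ref{sec:reduction} reduces to bounded values. Section~\ref{sec:structure} extracts a small description from an optimal menu, and Section~\ref{sec:realize} turns it into an algorithm. Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Buyers and Revenue}

Fix a loopless matroid on $[n]$, $n\ge2$, given by an independence oracle. Let $\rho$ be its rank function and $P$ the convex hull of its independent sets. A \emph{type} $v\in\mathbb{R}^n_{\ge0}$ values a set $S$ at
\[
v(S)=\max\Big\{\sum_{i\in I}v_i: I\subseteq S\text{ independent}\Big\}.
\]
For vectors that are not types, such as allocations and caps, $x(S)$ is the plain sum. The type is drawn from $D=\prod_iD_i$, where each $D_i$ has finite support and is listed explicitly with rational entries.

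A \emph{menu} $M$ is a set of pairs (random set, nonnegative price) that contains $(\emptyset,0)$. The buyer maximizes expected value minus price, breaking ties toward higher prices. We write $\REV_M(D)$ for the expected payment, $\REV(D)$ for its maximum, and $\CAP_i(M)$ for the largest probability with which an option awards item $i$.

A menu is \emph{linear} if it is finite and its lotteries use only independent sets. Such a lottery has marginals $x\in P$ and value $v\cdot x$. Any menu can be made linear without lowering its revenue or raising its caps: keep only the purchased options, and replace each type's set by her best independent subset of it.

\subsection{Menu Complexity}

The \emph{menu complexity} of $M$ is $|M|$. Its \emph{(weak) symmetric menu complexity}~\cite{KMSSW19} is the least number of orbits whose union is $M$. Here an orbit is the set of images of one option under a group of item permutations, and different orbits may use different groups.

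\begin{defn}[Capped menu]
Let $\kappa\in[0,1]^n$ have entries that are multiples of $1/L$. The \emph{capped option} $(\kappa,p)$ offers, at price $p$, the uniform lottery over any sets $S_1,\dots,S_L$ such that each item $i$ lies in at most $L\kappa_i$ of them. A \emph{capped menu with denominator $L$} is a union of capped options.
\end{defn}

\section{Overview: Formal Statements}\label{sec:overview}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are constants $L,f$ and a randomized polynomial-time algorithm with the following guarantee. Given a matroid and $D$, it outputs a capped menu $M$ with denominator $L$ and at most $n^f$ capped options. With probability at least $2/3$,
\[
\REV_M(D)\ge(1-\eps)\REV(D).
\]
The buyer's favorite lottery in $M$ can be found in polynomial time. The symmetric menu complexity of $M$ is at most $n^f$, and its menu complexity is at most $2^{fn}$.
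\end{theorem}

\begin{theorem}\label{thm:lower}
For every $n$ divisible by $3$ there are a partition matroid and an i.i.d.\ distribution $D$ with three values such that $\REV(D)\ge17n/48-o(n)$, while every menu $M$ satisfies
\[
\REV_M(D)\le n/3+\sqrt{n\ln|M|}+O(1).
\]
\end{theorem}

Theorem~\ref{thm:main} reduces to a bounded problem in which the seller pays a fee for high caps. A \emph{bounded instance} has values in $[0,1]$, $\E\,v([n])\le1$, and fees $h_i\ge0$ with $\sum_ih_i\le1$. The \emph{profit} of $M$ is $\REV_M(D)-\sum_ih_i\CAP_i(M)$, and $\OPT$ is the largest profit.

\begin{proposition}\label{prop:bounded}
For every $\eps>0$, a randomized polynomial-time algorithm takes a bounded instance and, with high probability, outputs a capped menu of profit at least $\OPT-O(\sqrt\eps)$, together with an estimate of its profit within $\eps$. The denominator and the exponent of the number of options depend only on $\eps$.
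\end{proposition}

The proof has three parts.
\begin{itemize}[itemsep=1pt]
\item Small values matter only through the caps that an option places on the items. Their worth under given caps is concentrated, so it can be added to the price.
\item All but constantly many large values can be ignored. After averaging within classes, the mechanism sees only how many of the remaining values lie in each class. This gives a \emph{blueprint} of constant size.
\item The algorithm guesses the blueprint and assigns items to classes fractionally. It then mixes a few random roundings of this assignment and merges their caps. Merging matters, because a single rounding can lose a constant fraction of the worth of the small values.
\end{itemize}

\section{Setup for Complete Proofs}\label{sec:setup}

For $y\ge0$ define
\[
g(y,v)=\max\{v\cdot x:x\in P,\ x\le y\},\qquad \rho_y(A)=\max\{x(A):x\in P,\ x\le y\}.
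\]
The function $g$ is concave in $y$. We use the following theorems of Edmonds (see~\cite[Chapters 40--44]{Sch03}). The set $\{x\in P:x\le y\}$ is a polymatroid, so all its maximal vectors have the same sum. Moreover,
\begin{equation}\label{eq:edmonds}
\rho_y(A)=\min_{A'\subseteq A}\big(\rho(A')+y(A\setminus A')\big),\qquad g(y,v)=\int_0^\infty\rho_y(\{i:v_i\ge\tau\})\,d\tau.
\end{equation}
If $Ly$ is integral, then $g(y,v)$ is attained by an average of $L$ independent sets, which can be found in polynomial time.

\begin{lemma}\label{lem:capped}
The best lottery in a capped option $(\kappa,p)$ is worth $g(\kappa,v)$. The option consists of at most $2^{Ln}$ lotteries, which form at most $(n+1)^{(L+1)2^L}$ orbits.
\end{lemma}
\begin{proof}
The best independent subsets of $S_1,\dots,S_L$ average to a vector in $P$ below $\kappa$, and the converse was just quoted. Take the group of permutations that preserve $\kappa$. An orbit is determined by the number of items having each cap and each membership pattern in $S_1,\dots,S_L$.
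\end{proof}

\begin{lemma}[Nudge]\label{lem:nudge}
Suppose an option of price $p$ gives a type utility within $r$ of her best. After all prices are multiplied by $1-\theta$, she pays at least $(1-\theta)(p-r/\theta)$.
\end{lemma}
\begin{proof}
Let her new choice have original price $p'$. Before the discount it beat the given option by at most $r$. The discount adds $\theta(p'-p)$ to this margin, so $r+\theta(p'-p)\ge0$.
\end{proof}

\begin{lemma}\label{lem:variance}
Let $v$ have independent coordinates in $[0,\theta]$. Let $\phi(v)$ be the maximum of $v\cdot x-p$ over a fixed compact set of pairs $(x,p)\in P\times\mathbb{R}$. Then $\mathrm{Var}\,\phi\le\theta\,\E\,v([n])$.
\end{lemma}
\begin{proof}
Let $x$ attain the maximum. Setting $v_i=0$ lowers $\phi$ by an amount in $[0,v_ix_i]$. The Efron--Stein inequality~\cite{BLM13} gives $\mathrm{Var}\,\phi\le\E\sum_i(v_ix_i)^2\le\theta\,\E\,v([n])$.
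\end{proof}

The next bound is the standard one from continuous greedy analysis~\cite{CCPV11}.

\begin{lemma}\label{lem:sample}
Let $x\in P$, and let $A$ contain each $i$ independently with probability at least $kx_i$. Then $\E\rho(A)\ge(1-e^{-k})\,x([n])$.
\end{lemma}
\begin{proof}
Let $A_\tau$ contain $i$ with probability $\tau kx_i$, and let $\phi(\tau)=\E\rho(A_\tau)$. The items outside the span of $A_\tau$ have $x$-mass at least $x([n])-\rho(A_\tau)$. Hence $\phi'\ge k(x([n])-\phi)$ on $[0,1]$.
\end{proof}

Finally, we use Le Cam's inequality~\cite{LeCam60}. If independent sources each emit at most one random point, with probabilities $p_i$, then the points are within total variation distance $\sum_ip_i^2$ of a Poisson process with the same intensity.

\section{Outline and Proofs: Reduction from Unbounded to Bounded}\label{sec:reduction}

The reduction in~\cite{KMSSW19} uses truncations that do not preserve the matroid, so we give a direct version. We quote one of its steps~\cite[Proposition 8.1]{KMSSW19}: if the buyer is subadditive over independent items and $H\ge\REV(D)/\eps$, then any menu collects $O(\eps)\REV(D)$ from types with two values above $H$.

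Assume $\REV(D)\le1$, and let $1/\eps\ge8$ be an integer. For $H\ge1/\eps$, put $\bar p=H^2/\eps$ and $T=\bar p/\eps$. Let $D^H$ be $D$ conditioned on all values being at most $H$. Let $h_i=\max_{z>T}z\Pr[v_i\ge z]$, attained at $z_i$, and define
\[
\Psi_H(M)=\REV_M(D^H)+\sum_ih_i(1-\CAP_i(M)).
\]
Let $H_1=1/\eps$ and $H_{k+1}=H_k^2/\eps^2$.

\begin{proposition}\label{prop:reduction}
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item $\E_{D^H}v([n])\le8H$ and $\sum_ih_i\le2$.
\item For some $k\le1/\eps$ and some menu $M$, we have $\Psi_{H_k}(M)\ge\REV(D)-O(\eps)$.
\item Any capped menu $M$ can be efficiently turned into one with revenue at least $\Psi_H(M)-O(\eps)$ on $D$, by deleting options and adding at most $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Offering any one item at price $z\ge2$ earns at most $1$, so $\sum_i\Pr[v_i\ge z]\le2/z$. Offering any one item $i$ at price $z_i$ therefore earns at least $\frac12\sum_ih_i$. Also $\REV(D^H)\le2$.

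Let $V=v([n])$ under $D^H$, with mean $\mu$. Lemma~\ref{lem:variance} gives $\mathrm{Var}\,V\le H\mu$. If $\mu>8H$, then the grand bundle at price $\mu/2$ sells with probability at least $1/2$ and earns more than $2$. So $\mu\le8H$ and $\E V^2\le72H^2$. In particular, prices above $\bar p$ contribute at most $72\eps$ on $D^H$.

(b) Take an optimal linear menu, with utility $u$ and allocation $x$. For some $k\le1/\eps$, the types whose largest value lies in $(H_k,H_{k+1}]$ contribute at most $\eps$. Put $H=H_k$, so that $T=H_{k+1}$. Let $M$ consist of the options priced at most $\bar p$. Types with all values at most $H$ contribute at most $\REV_M(D^H)+O(\eps)$. Types with two values above $H$ contribute $O(\eps)$.

The remaining types have one value $v_i=z>T$ and all others at most $H$. Fix those others, and let $V$ be their joint value. Put
\[
\psi(z)=u(z,v_{-i})+\bar p-z\,\CAP_i(M),\qquad \psi'(z)=x_i(z,v_{-i})-\CAP_i(M).
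\]
The function $\psi$ is convex and nonnegative, $\psi'$ is a subgradient, and $\psi(0)\le V+\bar p$. The payment is at most $\phi(z)+V+\bar p$, where $\phi(z)=z\psi'(z)-\psi(z)$.

Let $r_1<\dots<r_m$ be the values of $D_i$ above $T$. Then $\phi(r_1)\le r_1\psi'(r_1)$. By convexity,
\[
\phi(r_j)-\phi(r_{j-1})\le r_j\big(\psi'(r_j)-\psi'(r_{j-1})\big),\qquad -\psi'(r_1)\le\psi(0)/T.
\]
Summing with the weights $\Pr[v_i\ge r_j]$ gives
\[
\E\big[\phi(v_i)\one(v_i>T)\big]\le h_i\big(1-\CAP_i(M)+(V+\bar p)/T\big).
\]
Now average over $v_{-i}$ and sum over $i$. The terms involving $V+\bar p$ total $O(\bar p/T)=O(\eps)$.

(c) Delete the options priced above $\bar p$. For each $i$, offer item $i$ alone at price $z_i(1-\CAP_i(M))-2\bar p$, provided that this exceeds $\bar p$. Types with all values at most $H$ ignore the new options, and they contribute at least $\REV_M(D^H)-O(\eps)$.

Given $v_i\ge z_i$, with probability $1-O(\eps)$ the other values are at most $H$ and jointly worth at most $\bar p$. The buyer then takes the new option for $i$ if it is listed. In either case she pays at least $z_i(1-\CAP_i(M))-3\bar p$. Sum over $i$, using $\sum_i\Pr[v_i>T]\le2/T$.
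\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:bounded}]
Suppose first that $\REV(D)\le1$. After division by $8H$, the pair $(D^H,h)$ is a bounded instance, and $\Psi_H$ is its profit plus a known constant. Apply Proposition~\ref{prop:bounded} with error $\eps/(8H)$ for each $H=H_k$, keep the best estimate, and apply part (c). This gives a menu with revenue $\REV(D)-O(\eps)$, and an estimate of $\REV(D)$ within $O(\eps)$.

In general, start with the upper bound $r=\E\sum_iv_i$ and run this procedure in units of $r$. If the estimate is below $r/4$, then $\REV(D)\le r/2$, so we halve $r$ and repeat. After polynomially many rounds we stop with $\REV(D)\ge r/8$. Rescaling $\eps$ and applying Lemma~\ref{lem:capped} completes the proof.
\end{proof}

\section{Outline and Proofs: From an Optimal Menu to a Blueprint}\label{sec:structure}

Fix a bounded instance. Steps 1 and 2 deal with small values. Steps 3 and 4 select the large values that matter and partition the items. Step 5 defines blueprints and proves Proposition~\ref{prop:blueprint}, the main result of this section.

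\subsection{Step 0: Constants}

Let $1/\eps$ be an integer. The notation $O(\cdot)$ hides only absolute constants. We fix the following quantities, in this order.
\begin{enumerate}[itemsep=1pt]
\item A number $\delta$ with $1/\delta$ an integer. The set $\cA$ of \emph{levels} consists of the multiples of $\eps\delta$ in $[\delta,1]$. Put $R=2/\delta$, $\gamma=\eps/R$, $R'=4\lceil\ln(1/\eps)\rceil/\gamma$ and $J=\lceil R'/\eps\rceil^2$.
\item A number $B$. Put $W=(B+2)R+R'$, $\zeta=\eps^2/(J(W+R)^2)$, $K=\lceil W/\zeta\rceil$, $K'=K+R$ and $Q=K/\eps$.
\item A small $\beta$, then large $N$, $L_0$ and $B'$. Put $B''=\beta(B'-B)/((B+1)N)$, which is as large as we like.
\item A large $B^*$, then a small $\eta$, then a small $\delta'$.
\end{enumerate}
In lines 3 and 4, each constant is large or small enough as a function of the earlier ones.

We will pick $\delta$ and $B$ by pigeonhole. The candidates for $\delta$ are $\delta_1=\eps$ and $\delta_{k+1}=\delta'(\delta_k)/2$, up to index $1/\eps$. Given $\delta$, the candidates for $B$ are $B_1=1$ and $B_{k+1}=B'(B_k)$, up to index $|\cA|R/\eps$. The constants in line 4 are chosen to work for every candidate $B$, so they depend only on $\eps$ and $\delta$.

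\subsection{Step 1: Separating Large and Small Values}

\begin{lemma}\label{lem:split}
For some candidate $\delta$, there are a flat $F$ with complement $\out$ and independent random vectors $\ell,s$, each with independent coordinates, such that:
\begin{itemize}[itemsep=1pt]
\item $\ell_i\in\{0\}\cup\cA$ and $s_i\in[0,\delta']$, with $s_i=0$ for $i\in F$;
\item $\rho(F)+\sum_{i\in\out}\Pr[\ell_i>0]\le R$;
\item under a coupling, $\E\max_S|v(S)-(\ell+s)(S)|=O(\eps)$.
\end{itemize}
Given $\delta$, the flat and the two distributions can be computed in polynomial time.
\end{lemma}

\begin{proof}
We have $\int_0^1\E\rho(\{i:v_i\ge\tau\})\,d\tau=\E\,v([n])\le1$. So for some candidate $\delta$, the part of this integral over $[\delta'/2,\delta]$ is at most $\eps$. Replace all values in $(\delta',\delta)$ by $0$. The expected joint value of the removed entries is at most twice that part of the integral. Round values of at least $\delta$ down to a level, which costs at most $\eps v([n])$.

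Let $\ell_i$ be the rounded large value, or $0$ if there is none. Let $F$ minimize $\rho(F)+\sum_{i\notin F}\Pr[\ell_i>0]$. We may take it to be a flat, and it can be found by submodular minimization. By~\eqref{eq:edmonds} and Lemma~\ref{lem:sample}, the minimum is at most $2\E\rho(\mathrm{supp}\,\ell)\le R$.

For $i\in\out$, draw $s_i$ independently from the law of the modified value given that it is not large. Couple so that the modified value equals $s_i$ whenever $\ell_i=0$. On any independent set, $\ell+s$ then differs from the modified values by at most $\delta'(\rho(\mathrm{supp}\,\ell)+\rho(F))$. This has expectation at most $\eps$.
\end{proof}

Fix this $\delta$. For small $\eps$ we have $\E(\ell+s)([n])\le2$, and the second moment is $O(1)$ by Lemma~\ref{lem:variance}. Write $q_{ia}=\Pr[\ell_i=a]$.

\subsection{Step 2: Replacing Small Values by Caps}

Every option we build will have a cap of at least $\gamma$ on each item of $\out$. For a vector $y\ge0$ on $\out$, define
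\[
G(y)=\E\,g(y+\gamma,s).
\]
The function $G$ is concave, and changing one coordinate of $y$ changes it by at most $\delta'$. The sum $\sum_i\E s_i$ can be arbitrarily large. The next lemma shows that, thanks to the minimum cap, only a bounded part of it matters.

\begin{lemma}\label{lem:core}
There are random variables $\bar s_i\ge0$, each a function of $s_i$ alone, and a random variable $d\ge0$, with the following properties. The means $\nu_i=\E\bar s_i$ sum to at most $R'$, and $\E d\le4\eps$. For all $y\ge0$ and $x\in P$,
\[
s\cdot x\le g(y+\gamma,s)+\sum_i\bar s_i(x_i-y_i-\gamma)_++d.
\]
Consequently, $G(y)\le G(y')+\sum_i\nu_i(y_i-y'_i)_++4\eps$.
\end{lemma}

\begin{proof}
Let $k=\lceil\ln(1/\eps)\rceil$. For $\tau>0$, put $A=\{i:s_i\ge\tau\}$ and $\lambda_i=\Pr[i\in A]$. Let $x^\tau$ attain $\rho_{\gamma\lambda/k}(\out)$, and let $F_\tau$ be a minimizer in~\eqref{eq:edmonds}. Then $x^\tau(F_\tau)=\rho(F_\tau)$, and Lemma~\ref{lem:sample} gives
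\begin{equation}\label{eq:Ftau}
\rho(F_\tau)+(\gamma/k)\,\lambda(\out\setminus F_\tau)=x^\tau(\out)\le2\E\rho(A).
\end{equation}

Split $A\cap F_\tau$ uniformly at random into $1/\gamma$ parts. By Lemma~\ref{lem:sample}, each part has expected rank at least $(1-\eps)\rho(F_\tau)$. Averaging one basis of each part gives a vector in $P$ with entries at most $\gamma$. So $d_\tau=\rho(F_\tau)-\rho_{\gamma\one}(A\cap F_\tau)$ has $\E d_\tau\le\eps\rho(F_\tau)$.

Let $\hat y=y+\gamma$, and let $A'$ be a minimizer for $\rho_{\hat y}(A)$ in~\eqref{eq:edmonds}. Submodularity and~\eqref{eq:edmonds} give
\[
\rho(A'\cup F_\tau)\le\rho(A')+\rho(F_\tau)-\rho(A'\cap F_\tau)\le\rho(A')+\hat y\big((A\cap F_\tau)\setminus A'\big)+d_\tau.
\]
Therefore
\[
x(A)\le\rho(A'\cup F_\tau)+x\big(A\setminus(A'\cup F_\tau)\big)\le\rho_{\hat y}(A)+d_\tau+\sum_{i\in A\setminus F_\tau}(x_i-\hat y_i)_+.
\]
Integrate over $\tau$, with $d=\int d_\tau\,d\tau$ and $\bar s_i=\int\one(s_i\ge\tau,\ i\notin F_\tau)\,d\tau$. The bounds on the means follow from~\eqref{eq:Ftau}. For the last claim, apply the inequality with caps $y'$ to the vector $x$ that attains $g(y+\gamma,s)$.
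\end{proof}

Consider any linear menu, with utility $u$ and allocation $x$. For a fixed vector $v\ge0$, put
\[
U(v)=\E\,u(v+s),\qquad X(v)=\E\,x(v+s),\qquad Y_i(v)=X_i(v+\eta\one_i).
\]
The function $U$ is convex and monotone, and $X(v)\in P$ is a subgradient of $U$ at $v$.

\begin{lemma}\label{lem:caps}
For every $v\ge0$, we have $\E[s\cdot x(v+s)]\le G(Y(v))+O(\eps)$.
\end{lemma}

\begin{proof}
By convexity,
\[
\eta\,x_i(v+s)\le u(v+s+\eta\one_i)-u(v+s),\qquad U(v+\eta\one_i)-U(v)\le\eta\,Y_i(v).
\]
Condition on $s_i$. Each of the two values of $u$ then has variance at most $2\delta'$, by Lemma~\ref{lem:variance}. Its conditional mean is within $\delta'$ of the corresponding value of $U$. Hence
\[
\E\big[(x_i(v+s)-Y_i(v))_+\mid s_i\big]=O(\sqrt{\delta'}/\eta)\le\eps/R'.
\]
Now apply Lemma~\ref{lem:core}, using that $\bar s_i$ depends only on $s_i$.
\end{proof}

\subsection{Step 3: Tracking Few Large Values}

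For $i\in\out$, define the \emph{weight} $w_i=\Pr[\ell_i>0]+\nu_i$, and draw an independent number of \emph{probes} $\omega_i\sim\mathrm{Poisson}(B^*w_i)$. Put $\omega_i=0$ on $F$, and let $\ell^+=\ell+\eta\omega$. Probes are used only in the analysis. They are numerous, but their total value has mean at most $\eps$.

Take a linear menu of profit $\OPT$ and multiply its prices by $1-\sqrt\eps$. Call the result $M^*$, and let $U,X,Y$ refer to it from now on. By Lemmas~\ref{lem:nudge} and~\ref{lem:split}, its profit on the types $\ell^++s$ is at least $\OPT-O(\sqrt\eps)$. By Lemma~\ref{lem:caps}, its expected payment given $(\ell,\omega)$ is at most
\begin{equation}\label{eq:payment}
\ell\cdot X(\ell^+)+G(Y(\ell^+))-U(\ell)+\eta\|\omega\|_1+O(\eps).
\end{equation}

Items of $F$ may have large values very often. For $i\in F$, let $\alpha_i=\E X_i(\ell^+)$, so that $\sum_{i\in F}\alpha_i\le R$. Consider the ratios $\Pr[\ell_i\ge a]/\alpha_i$ for $a\in\cA$. For some candidate $B$, the items that have a ratio in $(B,B']$ have total $\alpha_i$ at most $\eps$. Fix this $B$. \emph{Discard} those items, the items of $F$ with $\alpha_i=0$, and the items of $\out$ with $w_i=0$.

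For a remaining item $i\in F$, call a level \emph{tracked} if its ratio is at most $B$. The \emph{floor} $f_i$ is the largest untracked level, or $0$ if there is none. Put $w_i=\Pr[\ell_i>f_i]+\alpha_i$. For a remaining item of $\out$, all levels are tracked and $f_i=0$. Then $\sum_iw_i\le W$, and
\begin{equation}\label{eq:dense}
f_i>0\quad\Longrightarrow\quad q_{if_i}\ge(B'-B)\alpha_i\ge B''\,\frac{w_i}{\beta/N}.
\end{equation}
So an item takes a positive floor value far more often than it takes a tracked value.

Write $\ell=t\vee e$, the coordinatewise maximum of two independent vectors. Here $t_i=\ell_i$ if this value is tracked, and $t_i=0$ otherwise. The entry $e_i$ has the law of $\ell_i$ given that it is not tracked, and is $0$ if this is impossible. Discarded items have $t_i=0$. The expected number of nonzero entries of $t$ is at most $W$.

\subsection{Step 4: Partitioning the Items}

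Call a set $c$ of items \emph{diffuse} if every item has weight at most $\beta w(c)$, and every flat of rank at most $K'$ either contains $c$ or meets it in weight at most $\beta w(c)$.

\begin{lemma}\label{lem:generic}
Every set $Z$ of undiscarded items can be split into a leftover of weight at most $\beta w(Z)$ and at most $\beta^{-K'-3}$ parts that are diffuse or singletons.
\end{lemma}

\begin{proof}
While the remainder has weight above $\beta w(Z)$, extract a part as follows. Start with $c$ equal to the remainder. If a flat of rank at most $K'$ holds more than a $\beta$ fraction of $c$ without containing it, replace $c$ by the intersection. The first such step leaves rank at most $K'$, and each later one lowers the rank. So there are at most $K'+1$ steps. Finally, if one item holds more than a $\beta$ fraction of $c$, keep only that item. The extracted part has weight at least $\beta^{K'+3}w(Z)$.
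\end{proof}

Given a partition of the undiscarded items into classes, the \emph{pattern} of $t$ is the multiset of pairs (class of $i$, $t_i$) over the items with $t_i>0$. Let $\mu_c$ be the distribution on class $c$ proportional to $w$. For a pattern $b$ and a class $c\subseteq\out$, put
\[
y^b_i=\E[Y_i(\ell^+)\mid b],\qquad y^b_c=\E_{i\sim\mu_c}\,y^b_i.
\]

\begin{lemma}\label{lem:regular}
There is a partition into at most $N$ classes with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item Items in one class lie on the same side of $F$ and have the same floor $f_c$. Their values of $\CAP_i(M^*)$ differ by at most $\eps$.
\item For each class $c$ and level $a>f_c$, the ratios $q_{ia}/w_i$ over $i\in c$ are either all below $\beta$, or all within a factor $1+\beta$ of one another. In the first case we call $(c,a)$ \emph{rare}.
\item Apart from \emph{junk} classes of total weight at most $\beta(W+1)$, each class is diffuse or a singleton and has weight at least $\beta/N$.
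\item $\displaystyle\sum_{|b|\le K}\Pr[b]\sum_{c\subseteq\out}\sum_{i\in c}w_i\,|y^b_i-y^b_c|\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bucketing gives a partition of bounded size satisfying (i) and (ii), and both properties survive refinement. Apply Lemma~\ref{lem:generic} to each class. Define the energy of a partition as $\E_b\sum_{c\subseteq\out}w(c)(y^b_c)^2$, which lies in $[0,W]$.

Suppose (iv) fails. By Cauchy--Schwarz, the same sum with squared differences exceeds $\eps^2/W$. Refine the partition so that, for every current pattern $b$ with $|b|\le K$, the number $y^b_i$ varies by at most $\eps/(2W)$ within each new class. Then apply Lemma~\ref{lem:generic} to each class again.

Passing to the new classes while keeping the old patterns raises the energy by at least $\eps^2/W-\eps^2/(4W)$. Passing to the new patterns cannot lower it, by Jensen's inequality. So (iv) holds after at most $2W^2/\eps^2$ rounds. The number of classes is then bounded in terms of $\eps,\delta,B,\beta$, and this bound is our $N$. Declare as junk the leftovers of the last round and all classes of weight below $\beta/N$.
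\end{proof}

Let $C$ be the set of classes that are not junk. Let $\cB$ be the set of patterns of positive probability that have at most $K$ elements and involve no junk class and no rare pair. The pattern of $t$ lies in $\cB$ with probability at least $1-2\zeta$. By~\eqref{eq:dense} and $B''>1$, singleton classes in $C$ have floor $0$.

\subsection{Step 5: Averaging Within Classes}

We now define the object that the algorithm will guess. The definition refers to $F$ and $\ell$, but not to $M^*$.

\begin{defn}[Blueprint]
A blueprint consists of the following data.
\begin{itemize}[itemsep=2pt]
\item A set $C$ of at most $N$ classes. A class is either a \emph{singleton} naming one item, or is labeled \emph{diffuse} and assigned a side of $F$. It has a floor $f_c\in\{0\}\cup\cA$, which is $0$ unless $c$ is diffuse and inside $F$. It also has a set $Z_c$ of at most $K'+1$ items, which for a singleton is just its item.
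\item Rates $\lambda_{ca}$ for diffuse $c$ and levels $a>f_c$. They are multiples of $\beta/(N|\cA|)$ and sum to at most $W$.
\item A set $\cB$ of patterns. A pattern is a multiset of at most $K$ \emph{slots} $j=(c_j,a_j)$ with $a_j>f_{c_j}$. It has at most one slot in each singleton class.
\item For each $b\in\cB$, a utility $U^b\in[0,K'+2]$ and caps $y^b_c\in[0,1]$, all multiples of $1/L_0$. We require $y^b_c=0$ unless $c$ is diffuse and outside $F$.
\item For each $b\in\cB$, a list of $L_0$ \emph{outcomes}. An outcome selects some slots of $b$, and at most $R$ \emph{floor units} from classes with positive floor. It must have a \emph{witness}: an independent set made of one element of $Z_c$ for each selected slot or unit of class $c$.
\end{itemize}
\end{defn}

Let $X^b_j$ be the fraction of outcomes that select slot $j$. Let $m^b_c$ be the average number of floor units of class $c$. Put
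\[
p^b=\sum_{j\in b}a_jX^b_j+\sum_cf_cm^b_c-U^b.
\]
Let $\kappa_c$ be the largest of the numbers $y^b_c$ and $X^b_j$ with $c_j=c$, over all $b\in\cB$. Let $\pi$ be the law of the following random multiset. Each diffuse pair $(c,a)$ appears $\mathrm{Poisson}(\lambda_{ca})$ times, independently. Each singleton $c=\{i\}$ contributes $(c,\ell_i)$ if $\ell_i>0$.

A \emph{matching} from $b$ to $b'$ pairs some slots of $b$ with slots of $b'$ in the same class. It must pair the slots of any singleton class that occurs in both. For $j\in b'$, let $\hat a_j$ be the level of its partner, or $f_{c_j}$ if it has none. The blueprint is \emph{truthful} if, for all $b,b'\in\cB$ and all matchings,
\begin{equation}\label{eq:ic}
U^b\ \ge\ U^{b'}+\sum_{j\in b'}(\hat a_j-a_j)X^{b'}_j+\sum_{j\in b\text{ unmatched}}a_j\,y^{b'}_{c_j}-2\eps.
\end{equation}

\begin{defn}[Assignment]
An assignment for a blueprint is a matrix $z=(z_{ic})\ge0$ with $\sum_cz_{ic}\le1$ that satisfies these linear constraints.
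\begin{enumerate}[label=(A\arabic*),itemsep=2pt]
\item A singleton class receives all of its item and nothing else. A diffuse class receives only items on its side of $F$.
\item For diffuse $c$ and $a>f_c$, we have $|\sum_iz_{ic}q_{ia}-\lambda_{ca}|\le\beta/(N|\cA|)$. For each item $i$, the sum of $z_{ic}q_{ia}$ over these pairs $(c,a)$ is at most $\beta W$.
\item Let $c$ be diffuse, and let $\Phi$ be a flat of rank at most $K'$ that does not contain $Z_c$. If $(c,a)$ occurs in $\cB$, then $\sum_{i\in\Phi}z_{ic}q_{ia}\le2\beta\sum_iz_{ic}q_{ia}$. If $f_c>0$, then $\sum_{i\notin\Phi}z_{ic}q_{if_c}\ge B''/2$.
\end{enumerate}
Writing $(y^bz)_i=\sum_cz_{ic}y^b_c$, its value is
\[
\VAL(z)=\sum_{b\in\cB}\pi(b)\big(p^b+G(y^bz)\big)-\sum_{i,c}h_iz_{ic}\kappa_c.
\]
\end{defn}

\begin{proposition}\label{prop:blueprint}
There is a truthful blueprint with $\pi(\cB)\ge1-3\zeta$ that has an assignment of value at least $\OPT-O(\sqrt\eps)$.
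\end{proposition}

\begin{proof}
Use the classes $C$, floors and patterns $\cB$ of Step 4. Let $z$ be the partition itself, with junk and discarded items unassigned. Let $Z_c$ be a basis of $c$, truncated to $K'+1$ items. A flat of rank at most $K'$ contains $c$ if and only if it contains $Z_c$. Obtain $\lambda_{ca}$ by rounding $\sum_{i\in c}q_{ia}$ down.

Constraints (A1)--(A3) follow from diffuseness, property (ii) and~\eqref{eq:dense}. By Le Cam's inequality and property (iii), the pattern of $t$ is within total variation distance $O(\beta W^2)$ of $\pi$. In particular, $\pi(\cB)\ge1-3\zeta$.

\paragraph{The averaged mechanism.} For $b\in\cB$, put $U^b=\E[U(\ell)\mid b]$. Keep the caps $y^b_c$ of Step 4 for diffuse classes in $C$ outside $F$, and set all other caps to $0$.

To draw an outcome, draw $\ell^+$ given $b$. Attach the items with $t_i>0$ to the slots, in random order among equal slots. Draw an independent set $I$ with marginals $X(\ell^+)$. Select the slots whose items lie in $I$. Also select one floor unit for each item of $I$ that has $t_i=0$ and lies in a class of $C$ with positive floor.

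The items that gave rise to the outcome form an independent set of size at most $K'$. Each such item $i\in c$ lies outside the span of the others, so some element of $Z_c$ does too. Exchanging the items one at a time produces a witness.

We analyze these exact averages with error $\eps$ in~\eqref{eq:ic}. Afterwards we round the utilities and caps, and approximate each lottery by a list of $L_0$ outcomes. For large $L_0$, this changes~\eqref{eq:ic} by at most $\eps$ and the value by $O(\eps)$.

\paragraph{Value.} Patterns outside $\cB$ contribute $O(\sqrt\zeta)$ to the revenue of $M^*$, by Cauchy--Schwarz. For $b\in\cB$ we average~\eqref{eq:payment}.

The term $\ell\cdot X(\ell^+)$ averages to at most $\sum_ja_jX^b_j+\sum_cf_cm^b_c$, plus a contribution from discarded and junk items of $F$. That contribution is at most their total $\alpha_i$, which is $O(\eps)$.

By concavity, $G(Y(\ell^+))$ averages to at most $G((y^b_i)_i)$. Since $\nu_i\le w_i$, Lemma~\ref{lem:core} and properties (iii) and (iv) let us replace $(y^b_i)_i$ by $y^bz$ at an average cost of $O(\eps)$. The caps dropped on singletons cost at most $N\delta'$.

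Property (i) gives $\kappa_c\le\CAP_i(M^*)+O(\eps)$ for all $i\in c$. Finally, replacing the law of the pattern by $\pi$ costs $O(\beta W^2K')\le\eps$. Hence $\VAL(z)\ge\OPT-O(\sqrt\eps)$.

\paragraph{Truthfulness.} We need two estimates in total variation distance.

First, given $b\in\cB$, the items attached to its slots are within $O(K^2\beta W)$ of independent draws from the distributions $\mu_{c_j}$. To see this, consider one diffuse class. The probability of a tuple of distinct items $i_j$ is proportional to $\prod_jq_{i_ja_j}/\Pr[t_{i_j}=0]$. By (ii) and $w_i\le\beta W$, this is proportional to $\prod_jw_{i_j}$ up to a factor $1+O(K\beta W)$. Independent draws collide with probability at most $K^2\beta$.

Second, let $c\in C$ be diffuse and draw $i\sim\mu_c$. If $f_c>0$, then setting $e_i=f_c$ changes the law of $e$ by at most $1/\sqrt{B''}$. Indeed, the likelihood ratio is
\[
\sum_i\mu_c(i)\,\frac{\one(e_i=f_c)}{\Pr[e_i=f_c]},
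\]
which has mean $1$ and variance at most $1/B''$ by~\eqref{eq:dense}. If $c\subseteq\out$, then adding one probe at $i$ changes the law of $\omega$ by at most $1/\sqrt{B''}$. Here the likelihood ratio is $\omega(c)/(B^*w(c))$, and $B^*w(c)\ge B''$.

Now fix a matching from $b$ to $b'$. Independently draw an item from $\mu_c$ for each matched pair and for each unmatched slot of either pattern, where $c$ is its class. The items are distinct except with probability $O(K^2\beta)$. They define vectors $t$ and $t'$ with patterns $b$ and $b'$.

Draw $e$ and $\omega$. Form $e^*$ by setting $e_i=f_c$ at the items of the unmatched slots of $b'$. Form $\omega^*$ by adding a probe at the item of each unmatched slot of $b$ that is diffuse and outside $F$. Put $v=t\vee e^*+\eta\omega^*$ and $v'=t'\vee e^*+\eta\omega^*$. Convexity gives
\[
U(v)\ge U(v')+(v-v')\cdot X(v').
\]
At the item of a slot $j\in b'$, the entry of $v-v'$ is $\hat a_j-a_j$. At the item of an unmatched slot $j\in b$, it is nonnegative, and it equals $a_j$ outside $F$. All other entries vanish.

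Take expectations, and drop the nonnegative terms that do not appear in~\eqref{eq:ic}. Removing the probes changes $U$ by at most $\eta\|\omega^*\|_1$, and without them $U\le K'+2$.
\begin{itemize}[itemsep=1pt]
\item By the second estimate, $(t,e^*)$ is close in law to $(t,e)$. So $\E U(v)$ is close to $U^b$.
\item We have $t'\vee e^*=t'\vee e$, and $(t',\omega^*)$ is close in law to $(t',\omega)$. So $\E U(v')$ is close to $U^{b'}$, and the allocation of slot $j\in b'$ averages to nearly $X^{b'}_j$.
\item Consider the item $i$ of an unmatched slot of $b$ in a diffuse class $c\subsete\out$. Keep its added probe, and remove the other added probes by the second estimate. Its allocation then averages to nearly $\E_{i\sim\mu_c}\E[Y_i(\ell^+)\mid b']=y^{b'}_c$.
\end{itemize}
The total error is
\[
O\Big(K'\big(K^2\beta W+K/\sqrt{B''}\big)+\eta(B^*W+K)\Big)\le\eps.
\]
This proves~\eqref{eq:ic}.
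\end{proof}

\section{Outline and Proofs: From a Blueprint to a Capped Menu}\label{sec:realize}

\subsection{Step 1: Building the Menu}

Let $z$ be an assignment for a blueprint. A \emph{rounding} $\sigma$ puts each item $i$ in class $c$ with probability $z_{ic}$, independently, and otherwise leaves it unassigned. A \emph{plan} for $\sigma$ consists of:
\begin{itemize}[itemsep=1pt]
\item a pattern $b\in\cB$, and a distinct \emph{named} item of class $c_j$ for each slot $j\in b$;
\item a vector $\varphi\ge0$ supported on classes with positive floor, with total at most $m^b_c$ on class $c$. Its entries are multiples of $1/(L_0Q)$ and are at most $1/Q$.
\end{itemize}
The cap vector of the plan is $\varphi$, plus $X^b_j$ on the item named for slot $j$, plus $y^b_{\sigma(i)}$ on each assigned item $i$ that is not named. The support of $\varphi$ has size at most $L_0QR$, so there are polynomially many plans.

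Draw roundings $\sigma_1,\dots,\sigma_J$. For each choice of one plan per rounding, with patterns $b_1,\dots,b_J$, list one capped option. Its cap vector $\kappa$ is the average of the $J$ cap vectors, plus $\gamma$ on $\out$, truncated at $1$. Its \emph{nominal price} is
\[
\frac1J\sum_kp^{b_k}+G(\bar y),\qquad\text{where }\ \bar y_i=\frac1J\sum_ky^{b_k}_{\sigma_k(i)}.
\]
Unassigned items contribute $0$ to $\bar y$. The listed price is $1-\sqrt\eps$ times the positive part of the nominal price.

\begin{proposition}\label{prop:realize}
If the blueprint is truthful and $\pi(\cB)\ge1-3\zeta$, then this menu has expected profit at least $(1-\sqrt\eps)\VAL(z)-O(\sqrt\eps)$ on $D$.
\end{proposition}

\subsection{Step 2: Analyzing the Buyer's Choice}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
We analyze the type $\ell+s$ at nominal prices, and return to $D$ at the end.

Under a rounding $\sigma$, the buyer's \emph{points} are the assigned items $i$ with $\ell_i>f_{\sigma(i)}$. Their classes and levels form her pattern. By (A2) and Le Cam's inequality, the points in diffuse classes are within $O(\beta W^2)$ of a Poisson process with intensities $z_{ic}q_{ia}$. Her pattern is thus within $O(\beta W^2)$ of $\pi$.

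\paragraph{Floor values are plentiful.} For each class $c$ with $f_c>0$, split its items of value $\ell_i=f_c$ at random into $Q$ batches. Call a batch \emph{rich} if it has an item outside every flat of rank at most $K'$ that does not contain $Z_c$.

A batch stochastically contains the union of $K'+1$ independent samples, each including $i$ with probability $z_{ic}q_{if_c}/(Q(K'+1))$. Expose these samples in turn. Suppose their span so far has rank at most $K'$ and does not contain $Z_c$. By (A3), the next sample then raises the rank, except with probability $\exp(-B''/(2Q(K'+1)))$. For large $B''$, all batches are therefore rich with probability at least $1-\zeta$.

Call the buyer \emph{good} if, under every rounding $\sigma_k$, her pattern $b_k$ lies in $\cB$ and all batches are rich. This fails with probability $O(J\zeta)$. For a good buyer, put $\bar U=\frac1J\sum_kU^{b_k}\ge0$.

\paragraph{Small values are concentrated.} Given the roundings, at most $|\cB|^J$ vectors $\bar y$ occur in the menu. Let $\Delta$ be the largest value of $|g(\bar y+\gamma,s)-G(\bar y)|$ among them. Lemma~\ref{lem:variance} gives $\E\Delta\le|\cB|^J\sqrt{2\delta'}\le\eps$.

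\paragraph{No option is worth much more than $\bar U$.} Consider any plan for $\sigma_k$, with pattern $b'$. Match each of the buyer's points to the slot for which it is named, if there is one. This is a matching from $b_k$ to $b'$.

A named item that is not a point has value $\ell_i$ at most its floor. She has at most $K$ points, so $\ell\cdot\varphi\le\sum_cf_cm^{b'}_c+K/Q$. The caps $y^{b'}_c$ are positive only in classes of floor $0$, where every item with $\ell_i>0$ is a point. By~\eqref{eq:ic}, the inner product of $\ell$ with the plan's cap vector is therefore at most $p^{b'}+U^{b_k}+3\eps$.

For a whole option, $g(\kappa,\ell+s)\le\ell\cdot\kappa+g(\kappa,s)$. On $\out$, the vector $\kappa$ agrees with $\bar y+\gamma$ (truncated at $1$) except at the at most $JK$ named items. So every option gives a good buyer utility at most
\begin{equation}\label{eq:upper}
\bar U+\Delta+\gamma\sum_{i\in\out}\ell_i+O(\eps).
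\end{equation}
The third term has mean at most $\gamma R=\eps$.

\paragraph{The honest option is worth about $\bar U$.} Under $\sigma_k$, let the buyer choose the pattern $b_k$ and name her own points, in random order among equal slots.

Take one outcome and its witness. Replace the witness elements of the selected slots by the named items, one at a time. For a singleton class nothing changes. For a diffuse class $c$, the other current elements span a flat of rank at most $K'$ that does not contain $Z_c$. In the Poisson process, the named item is a fresh draw proportional to $z_{ic}q_{ia}$. By (A3), it lies in that flat with probability at most $2\beta$. If this ever happens, she abandons the outcome.

Next pick a uniformly random batch in each class. Replace the witness elements of the floor units by items of these batches, one at a time. Richness lets her keep the set independent.

Average the resulting sets over outcomes and batches. This gives a vector in $P$. Its part on the batches is a valid $\varphi$, and its entry on the item named for slot $j$ is at most $X^{b_k}_j$. Averaging also over $k$ gives a vector $x\in P$, of total at most $K'$, with
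\[
\ell\cdot x=\frac1J\sum_k\big(p^{b_k}+U^{b_k}\big)-\xi.
\]
Here $\xi\ge0$ is the value of the abandoned outcomes. Its mean is $O(K'(\beta K+\beta W^2))\le\eps$.

Now take a vector attaining $g(\bar y+\gamma,s)$ and zero it on $F$ and on the named items. Call the result $x'$. Extend $x$ to a maximal vector of $P$ below $x+x'$. Its total is at least that of $x'$, so at most $K'$ units of $x'$ are left out. The extension respects the caps of the honest option. That option therefore gives her utility at least
\begin{equation}\label{eq:lower}
\bar U-\Delta-\xi-\delta'(JK+K').
\end{equation}

\paragraph{The honest price.} For a pattern $b\notin\cB$, put $p^b=0$ and $y^b=0$. The honest nominal price is then defined for every buyer. Its first term has mean $\sum_{b\in\cB}\pi(b)p^b\pm O(\eps)$.

For the second term, fix $\ell$. The vectors $(y^{b_k}_{\sigma_k(i)})_i$ are independent and identically distributed across $k$. Let $\tilde y$ be their mean, so that $\E|\bar y_i-\tilde y_i|\le1/\sqrt J$. Lemma~\ref{lem:core} gives
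\[
\E\,G(\bar y)\ge G(\tilde y)-R'/\sqrt J-4\eps.
\]
If $\ell_i=0$, then the class of $i$ is independent of the pattern, so $\tilde y_i=\E[(y^{b_1}z)_i\mid\ell]$. The other coordinates in $\out$ number at most $R$ on average, and each affects $G$ by at most $\delta'$. By concavity, the second term has mean at least $\sum_{b\in\cB}\pi(b)G(y^bz)-O(\eps)$.

The positive part of the honest price has second moment $O((W+R)^2)$. By Cauchy--Schwarz, buyers who are not good account for at most $O((W+R)\sqrt{J\zeta})=O(\eps)$ of its mean.

\paragraph{Conclusion.} By~\eqref{eq:upper} and~\eqref{eq:lower}, the honest option is within $O(\eps)$ of a good buyer's best choice, in expectation. By Lemma~\ref{lem:split}, the same holds for the coupled type from $D$. Raising negative prices to $0$ makes no option more attractive, and if the honest price is negative she pays more than it anyway. Lemma~\ref{lem:nudge} with $\theta=\sqrt\eps$ shows that the expected revenue is at least
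\[
(1-\sqrt\eps)\sum_{b\in\cB}\pi(b)\big(p^b+G(y^bz)\big)-O(\sqrt\eps).
\]
Finally, the cap of item $i$ in the menu is at most $\frac1J\sum_k\kappa_{\sigma_k(i)}+\gamma+1/Q$. So the expected fee is at most $\sum_{i,c}h_iz_{ic}\kappa_c+O(\eps)$.
\end{proof}

\subsection{Step 3: The Algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Enumerate the candidates $\delta$ and $B$, and all blueprints. Apart from the constantly many items in the sets $Z_c$, a blueprint has constant size. So there are polynomially many.

Replace $G$ by an empirical average over $\mathrm{poly}(n)$ samples of $s$. The function $g(\cdot,s)$ is bounded by $n$ and is $n$-Lipschitz in the maximum norm. By Hoeffding's inequality and a union bound over a grid, the empirical average is within $\eps$ of $G$ everywhere, with high probability. Using it changes values and prices by at most $\eps$, which the proof above absorbs.

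For each blueprint, maximizing $\VAL(z)$ is now a linear program. It has one vector in $P$ for each pattern and sample, and $P$ has a polynomial-time separation oracle. Constraint (A3) involves at most $(n+1)^{K'}$ flats. Solve the program, build the menu several times with fresh roundings, and estimate each profit by sampling. Prices are bounded by a constant, so polynomially many samples suffice. Output the best menu found.

For the blueprint of Proposition~\ref{prop:blueprint}, Proposition~\ref{prop:realize} gives expected profit $\OPT-O(\sqrt\eps)$. No menu has profit above $\OPT$. By Markov's inequality, each trial achieves $\OPT-O(\sqrt\eps)$ with probability at least $1/2$. All caps are multiples of $\gamma/(JL_0Q)$, and we take a common denominator over the finitely many candidates.
\end{proof}

\section{Outline and Proofs: Exponential Menu Complexity}\label{sec:lower}

The instance has rare high values, which make high caps costly, and common low values. Under caps of $1/2$, a buyer who wants two items of a group can arrange to get one of them for sure. A lottery fixed in advance cannot do this for every pair.

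\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Split the items into $k=n/3$ groups of three. The buyer can use one item from each group. Let $H=n^2$. Each value is $H$ with probability $1/(4H)$, and is otherwise uniform on $\{0,1\}$. Call a type \emph{ordinary} if it has no value $H$.

\paragraph{A good capped menu.} Offer the caps $\kappa_i=1/2$ at price $11k/16-k^{2/3}$, and each single item at price $H/2-k$.

To an ordinary type, a group is worth $1/2$ under these caps if it contains one item of value $1$, and is worth $1$ if it contains more. The mean is $\frac38\cdot\frac12+\frac12=\frac{11}{16}$. By Chebyshev's inequality, she buys the capped option with probability $1-o(1)$.

A type with exactly one value $H$ gets utility $H/2+k$ from buying that item alone, and less from the capped option. These types contribute $n/8-o(n)$. The total is $11k/16+3k/8-o(k)=17k/16-o(k)$.

\paragraph{Short menus.} Let $M$ be any menu. Let $M_0$ be the set of options bought by ordinary types, and put $\kappa_i=\CAP_i(M_0)$. These options cost at most $k$.

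Types with two or more values $H$ contribute $O(n^2/H)=O(1)$, since they pay at most their value. A type whose only value $H$ is on item $i$ has utility at least $H\kappa_i-k$, so she pays at most $H(1-\kappa_i)+2k$. Such types contribute at most $\frac14\sum_i(1-\kappa_i)+O(1)$.

A fixed set with $r$ items of a group is worth $1-2^{-r}\le(1+r)/4$ to an ordinary type, on average. So each option of $M_0$ has mean value at most $k/4+\frac14\sum_i\kappa_i$. Its value is a sum of $k$ independent terms in $[0,1]$. By Hoeffding's lemma, the expected maximum over $M_0$ exceeds this bound by at most $\sqrt{k\ln|M|/2}$. An ordinary type pays at most that maximum.

Adding the three contributions, the caps cancel and we obtain
\[
\REV_M(D)\le k/4+3k/4+\sqrt{k\ln|M|/2}+O(1).\qedhere
\]
\end{proof}

\end{document}
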